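\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\eps}{\varepsilon}
\newcommand{\CONGEST}{\ensuremath{\mathsf{CONGEST}}}
\newcommand{\LOCAL}{\ensuremath{\mathsf{LOCAL}}}
\newcommand{\poly}{\operatorname{poly}}
\newcommand{\ties}{\operatorname{ties}}
\newcommand{\cP}{\mathcal P}
\newcommand{\tO}{\widetilde O}

\title{Deterministic Distributed Vertex Coloring:\\ Faster, and with Small Messages}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We present two deterministic coloring algorithms for the \CONGEST{} model. The first solves $(\mathit{degree}+1)$-list coloring, and hence $(\Delta+1)$-coloring, in $\tO(\log^2 n)$ rounds. The second computes a $(1+\eps)\Delta$-coloring, for any constant $\eps>0$, in $\tO(\log^{3/2}n)$ rounds.

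For both problems, the best previous bound with $O(\log n)$-bit messages is the $O(\log^2\Delta\cdot\log n)$ of Ghaffari and Kuhn [FOCS'21], which is cubic in $\log n$ for large degrees. The later improvements use unbounded messages. Our second bound is also below the $\tO(\log^{5/3}n)$ that Ghaffari and Grunau [FOCS'24] obtain with unbounded messages.

Neither algorithm computes a network decomposition. They grow low-diameter clusters while they color. In each phase, a typical node is either colored or brought closer to seeing few clusters in its neighborhood, and one weight function accounts for both kinds of progress.
\end{abstract}

\section{Introduction}

Local rounding gave a simple polylogarithmic-time deterministic algorithm for $(\Delta+1)$-coloring that uses small messages~\cite{GK21}. Its round complexity has since been improved, but only by algorithms that exchange large messages. In this paper we improve it with small messages. We begin with the model and the known bounds, and then state our results.

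\subsection{Background on the Coloring Problem}

\paragraph{Model.} The network is a graph $G=(V,E)$ with at most $n$ nodes and maximum degree at most $\Delta$. Nodes have distinct $O(\log n)$-bit identifiers and know $n$ and $\Delta$. In each synchronous round, a node may send a message to each neighbor. Messages have $O(\log n)$ bits in the \CONGEST{} model and are unbounded in the \LOCAL{} model. Local computation is unrestricted in both. In \emph{$(\mathit{degree}+1)$-list coloring}, each node $v$ has a list of more than $\deg(v)$ colors. It must choose one of them so that adjacent nodes choose different colors.

\paragraph{State of the Art.} Linial~\cite{Lin92} asked whether $(\Delta+1)$-coloring has a deterministic polylogarithmic-time algorithm. Rozho\v n and Ghaffari~\cite{RG20} gave one by means of network decomposition, and Bamberger, Kuhn, and Maus~\cite{BKM20} transferred it to \CONGEST. Ghaffari and Kuhn~\cite{GK21} then gave a direct algorithm. It solves $(\mathit{degree}+1)$-list coloring in $O(\log^2C\cdot\log n)$ \CONGEST{} rounds when the colors come from a space of size $C$. For $(\Delta+1)$-coloring this is $O(\log^2\Delta\cdot\log n)$.

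In \LOCAL, Ghaffari and Grunau improved the bound to $\tO(\log^2n)$~\cite{GG23} and then to $\tO(\log^{5/3}n)$~\cite{GG24}. These algorithms gather the topology of large neighborhoods. In \CONGEST, the bound of~\cite{GK21} has remained the best known; see the recent overview in~\cite{FK26}. We know of no better $n$-dependent bound there even for $O(\Delta)$ colors.

\subsection{Our Contribution}

Our first result removes almost a logarithmic factor from the \CONGEST{} bound. It also removes the dependence on the size of the color space.

\begin{theorem}\label{thm:list}
There is a deterministic \CONGEST{} algorithm that solves $(\mathit{degree}+1)$-list coloring, with colors from $\{1,\dots,\poly(n)\}$, in
\[
O\big(\log n\cdot\min\{\log^2\Delta,\ \log n\cdot\log^3\log n\}\big)
\]
rounds.
\end{theorem}

Going through the color classes of a network decomposition one at a time takes about $\log^2n$ rounds even with unbounded messages~\cite{GG24}. Our second result goes polynomially below this barrier with small messages, at the price of a few more colors.

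\begin{theorem}\label{thm:slack}
For every constant $\eps\in(0,1]$, there is a deterministic \CONGEST{} algorithm that computes a $\lceil(1+\eps)\Delta\rceil$-coloring in
\[
O\big(\log n\cdot\min\{\log\Delta\cdot\log^2\log\Delta,\ \sqrt{\log n}\cdot\log^3\log n\}\big)
\]
rounds.
\end{theorem}

\paragraph{What we do not obtain.} We do not get below $\log^2n$ rounds for exactly $\Delta+1$ colors, and we prove no lower bound. Also, the $\tO(\log^{3/2}n)$-round algorithm finds certain tables of hash functions by exhaustive local search. The model allows this, but we do not give an explicit construction.

\subsection{Our Method in a Nutshell}

The algorithm of~\cite{GK21} derandomizes a trial in which each node picks a random color from its list, and it repeats the trial $O(\log n)$ times. One trial is derandomized by halving the sets of candidate colors $\log\Delta$ times. Each halving may increase the expected number of conflicts only by a factor $1+O(1/\log\Delta)$. The increase is caused by neighbors that decide simultaneously, so the nodes take turns, and one halving costs $\Theta(\log\Delta)$ rounds.

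\paragraph{Clusters instead of turns.} Suppose the nodes are grouped into clusters, and each neighborhood meets far fewer clusters than there are candidates left. A cluster can then choose its halves so that its effect on a typical neighbor nearly cancels, whatever the other clusters do. With $2^j$ candidates left, clusters of radius $O(\log n/j)$ suffice. These radii sum to $\tO(\log n)$. We use clusters for $j$ above roughly $\sqrt{\log n}$ and take turns for the remaining halvings, at cost $O(\log n)$. The idea of rounding first inside such clusters and then locally comes from~\cite{GG23}. To carry it out for lists with small messages, we let each node describe its candidates by the interval that they span. This gives an estimate of the conflicts that needs $O(1)$ messages per edge and halving, in any polynomial color space.

\paragraph{Promote or color.} We never compute a partition that is good for all nodes. Clusters are defined by head starts of their centers, as in~\cite{MPX13}. A node that sees too many clusters asks for one of their centers to be promoted, and a sparse set of promotions satisfies almost all such requests. Each node can benefit from only $O(\sqrt{\log n})$ promotions. We therefore give nodes weights that drop when they benefit. In each phase, nodes that see few clusters try to get colored and the others ask for promotions.

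\paragraph{Going below $\log^2n$.} With $(1+\eps)\Delta$ colors, one phase of $\tO(\log n)$ rounds reduces the uncolored weight by a factor $2^{\Omega(\sqrt{\log n})}$. The clusters first assign almost every participating node to a block of $2^{O(\sqrt{\log n})}$ colors in which it has room. We then run $O(\sqrt{\log n})$ trials inside the blocks. For this to fit into the phase, a trial on $2^x$ colors must take $\tO(x)$ rounds rather than $O(x^2)$. We achieve this by letting nodes choose the bits of their colors on staggered timetables, so that neighbors rarely choose the same bit position at the same time.

\subsection{Other Related Work}

\paragraph{Rounding and clustering.} Deterministic local rounding was introduced for matchings by Fischer~\cite{Fis20}. Faour et al.~\cite{FGG23} extended the method of~\cite{GK21} to general pairwise objectives. Repeatedly sampling clusters, and retiring the nodes that see few of them, goes back to Baswana and Sen~\cite{BS07}. Derandomizations of such processes appear in~\cite{GGH23,GG23,GG24}. In particular,~\cite{GG24} samples at rate $p$ with failure fraction $\poly(p)$ in about $\log(1/p)$ \LOCAL{} rounds, and it shares work between successive clusterings. Our Lemma~\ref{lem:sample} is a one-sided, small-message relative of that sampling result. Choosing seeds over a cluster's spanning tree was used for coloring in~\cite{BKM20}. Our tables of hash functions follow Newman's argument~\cite{New91}, which was used for randomized coloring in~\cite{HN21}.

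\paragraph{Other regimes.} As a function of $\Delta$, a $(\Delta+1)$-coloring can be computed in $O(\sqrt\Delta+\log^*n)$ \CONGEST{} rounds~\cite{FK26}. With $\Delta^{1+\eta}$ colors, for constant $\eta>0$, $O(\log\Delta\cdot\log n)$ rounds suffice~\cite{BE11}. With randomization, $\poly(\log\log n)$ \CONGEST{} rounds suffice for list coloring~\cite{HNT22}.

\subsection{Mathematical Preliminaries and Outline}

We write $N(v)$ for the neighborhood of $v$ and $N[v]=N(v)\cup\{v\}$. Logarithms are binary, and they are taken to be at least $1$ inside $O(\cdot)$. The notation $\tO(f)$ hides factors $\poly(\log f)$. Throughout,
\[
\ell=\lceil\log n\rceil,\qquad s=\lceil\sqrt\ell\,\rceil .
\]
Since $n$ is only an upper bound, we may assume that it exceeds any given constant. A color is \emph{available} to $v$ if it is in the list of $v$ and no neighbor of $v$ has taken it. Colored nodes announce their colors and keep relaying messages.

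For a bit string $z=z_0\dots z_{b-1}$, let $P_z(\alpha)=\sum_iz_i\alpha^i$, evaluated in a finite field of characteristic~$2$. The polynomials of two distinct $b$-bit strings agree at fewer than $b$ points.

We use Hoeffding's inequality and the following Chernoff bound. If $Z$ is a sum of independent indicators with mean $\mu$, then for $0<\eta\le1$ and $\tau\ge0$,
\begin{equation}\label{eq:chernoff}
\Pr[Z\ge(1+\eta)\mu+\tau]\le e^{-\eta\tau/2}.
\end{equation}
This follows from Markov's inequality applied to $(1+\eta)^Z$.

Section~\ref{sec:tools} states our basic tools. Section~\ref{sec:grow} shows how to grow clusters while coloring. Section~\ref{sec:round} gives the two rounding procedures, and Section~\ref{sec:alg} proves the two theorems. Section~\ref{sec:sample} contains the deferred proof of the cluster sampling lemma.

\section{Defective Colorings and Cluster Sampling}\label{sec:tools}

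We use three known results. All of them hold deterministically in \CONGEST.

\begin{lemma}\label{lem:known}
Let $H$ be a graph of maximum degree $D$ with a proper $q$-coloring, where $q\le\poly(n)$.
\begin{enumerate}
\item[(a)] \textup{(\cite{Lin92})} A proper $O(D^2)$-coloring can be computed in $O(\log^*q)$ rounds.
\item[(b)] \textup{(\cite{Kuh09})} For $0<\gamma\le1$, an $O(1/\gamma^2)$-coloring in which each node has at most $\gamma D$ neighbors of its own color can be computed in $O(\log^*q)$ rounds.
\item[(c)] \textup{(\cite[Lemma 2.3]{GK21})} Suppose each edge has a nonnegative weight known to its endpoints. For an integer $K\ge1$ and $0<\delta\le1$, a $K$-coloring whose monochromatic edges carry at most a $(1+\delta)/K$ fraction of the total weight can be computed in $O(K/\delta+\log^*q)$ rounds.
\end{enumerate}
\end{lemma}

\begin{definition}[Partition, Aggregation]
A \emph{partition of radius $R$} divides $V$ into clusters. Each cluster has a spanning tree of depth at most $R$, rooted at its \emph{center}. Each node knows its parent and the centers of itself and its neighbors.

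In an \emph{aggregation}, each node $v$ submits an $O(\log n)$-bit integer to each cluster that meets $N[v]$. Each center learns the sum submitted to its cluster. It replies with an $O(\log n)$-bit message, which reaches the nodes of the cluster and their neighbors.
\end{definition}

An aggregation takes $O(R+1)$ rounds. Indeed, $v$ hands its number for a cluster $X$ to one node of $N[v]\cap X$, so no edge carries two such numbers in the same direction. The trees are disjoint, so all clusters then sum and reply in parallel.

\begin{lemma}[Averaging]\label{lem:avg}
Let $y=O(\ell)$. Suppose each node $v$ has, for each cluster meeting $N[v]$, a cost function from $\{0,1\}^y$ to the integers in $[0,\poly(n)]$. With $O(y)$ aggregations, each cluster finds a string whose total cost is at most its average total cost over $\{0,1\}^y$.
\end{lemma}
\begin{proof}
Fix the bits one at a time. For each value of the next bit, aggregate the sum of the costs of all strings that extend the resulting prefix. Keep the value with the smaller sum.
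\end{proof}

The next lemma selects a sparse set of clusters that reaches almost all nodes that see many clusters. The sampling rate and the failure fraction are both exponentially small in $t$, while the time is nearly linear in $t$. We prove it in Section~\ref{sec:sample}.

\begin{lemma}[Cluster Sampling]\label{lem:sample}
Let $1\le t\le\ell$ be an integer. Suppose the clusters of a partition have positive integer costs with sum at most $K$. Let $U$ be a set of nodes with positive integer weights with sum at most $W$, where $K,W\le\poly(n)$ are known to all nodes. Suppose that $N[v]$ meets at least $2^{15t}$ clusters for each $v\in U$.

With $O(t\log^2\ell)$ aggregations, we can select clusters of total cost at most $4^{-t}K$ such that the nodes $v\in U$ for which $N[v]$ meets no selected cluster have total weight at most $4^{-t}W$.
\end{lemma}

\section{Growing Clusters While Coloring}\label{sec:grow}

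A \emph{scale} is an integer $k\ge0$ with $s_k:=2^ks\le\ell$. There are $O(\log\ell)$ scales. We put $Q_k=2^{15s_k}$.

\begin{definition}[Calm Instance]
Suppose we have a partition $\cP_k$ of $G$ for each scale $k$. A node $v$ is \emph{crowded at scale $k$} if $N[v]$ meets at least $Q_k$ clusters of $\cP_k$. It is \emph{calm} if it is crowded at no scale. A \emph{calm instance} consists of partitions $\cP_k$ of radius $O(\ell/s_k)$, a set $A$ of uncolored calm nodes, and positive integer weights $w(v)\le\poly(n)$ on $A$.
\end{definition}

It suffices to make progress on calm instances.

\begin{lemma}[Promote or Color]\label{lem:promote}
Let $U\subseteq V$ and $2^{-s}\le\rho\le0.999$. Suppose a $T$-round procedure does the following on every calm instance with $A\subseteq U$. It extends the current proper partial coloring to a part of $A$, and it leaves weight at most $\rho\,w(A)$ of $A$ uncolored. Then all of $U$ can be colored in
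\[
O\Big((T+\ell\log^3\ell)\cdot\frac{\ell}{\log(1/\rho)}\Big)
\]
rounds.
\end{lemma}
\begin{proof}
For each scale $k$, each node $c$ has an integer head start $h_k(c)$, which is initially $0$. We maintain the invariant
\begin{equation}\label{eq:budget}
\sum_{c\in V}2^{s_kh_k(c)}\le2n .
\end{equation}
It implies $h_k(c)\le(\ell+1)/s_k$.

\paragraph{The partitions.} Let
\[
f_k(v)=\max_{c}\big(3h_k(c)-\operatorname{dist}(v,c)\big).
\]
The center of $v$ in $\cP_k$ is the maximizer with the smallest identifier. We have $0\le f_k(v)\le3(\ell+1)/s_k$, and the values of $f_k$ at adjacent nodes differ by at most $1$.

If $v$ has center $c\ne v$, then the next node $v'$ on a shortest path from $v$ to $c$ also has center $c$. Otherwise, the center that $v'$ prefers to $c$ would also be preferred by $v$. Moreover, $\operatorname{dist}(v,c)\le3h_k(c)$, because $f_k(v)\ge0$. So $\cP_k$ has radius $O(\ell/s_k)$. It is computed in $O(\ell/s_k)$ rounds by letting each node repeatedly forward the best pair of value and center that it knows.

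Suppose the cluster of $c$ contains a node $u\in N[v]$. Then
\[
3h_k(c)-\operatorname{dist}(v,c)\ge f_k(u)-1\ge f_k(v)-2 .
\]
Hence increasing $h_k(c)$ by one increases $f_k(v)$ by at least one.

\paragraph{The weights.} Let $F(v)=\sum_kf_k(v)$. This is an integer between $0$ and $F^*=\lfloor6(\ell+1)/s\rfloor$. Let $a=\lceil\log(1/\rho)\rceil\le s$ and
\[
w(v)=2^{a(F^*-F(v))}.
\]
These are integers between $1$ and $2^{6(\ell+1)}$, and they never increase. We maintain a globally known upper bound $W$ on the total weight of the uncolored nodes of $U$. Initially $W=n\,2^{6(\ell+1)}$.

\paragraph{One phase.} Compute the partitions and the weights. Run the given procedure on the set $A$ of calm uncolored nodes of $U$. Then, for each scale $k$, apply Lemma~\ref{lem:sample} to $\cP_k$ and to the uncolored nodes of $U$ that are crowded at scale $k$. Use $t=s_k$, the cost $2^{s_kh_k(c)}$ for the cluster of $c$, and the bounds $K=2n$ and $W$. Increase $h_k(c)$ by one for each selected center $c$.

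A scale takes $O(s_k\log^2\ell\cdot\ell/s_k)$ rounds, so the phase takes $O(T+\ell\log^3\ell)$ rounds.

The calm nodes keep weight at most $\rho\,w(A)$. A crowded node that sees a selected cluster has its weight multiplied by at most $2^{-a}\le\rho$. The other crowded nodes weigh at most $\sum_k4^{-s_k}W\le2\cdot4^{-s}W$. So the new total is at most
\[
(\rho+2\cdot4^{-s})W\le\rho(1+2^{1-s})W\le\sqrt\rho\,W,
\]
and we replace $W$ by $\sqrt\rho\,W$. After $O(\ell/\log(1/\rho))$ phases we have $W<1$, and all of $U$ is colored.

Finally, the sum in~\eqref{eq:budget} is at most $n$ at the start. A phase increases it by at most $2^{s_k}4^{-s_k}\cdot2n\le2^{1-s}n$. There are $O(\ell)\le2^{s-1}$ phases, so~\eqref{eq:budget} holds throughout.
\end{proof}

\section{Rounding Color Choices}\label{sec:round}

This section derandomizes a single color trial in two settings. For an assignment of colors $c_v$ to the nodes of a graph, let $\operatorname{conf}(v)$ be the number of neighbors $u$ of $v$ in that graph with $c_u=c_v$.

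\subsection{Rounding Arbitrary Lists}

\begin{lemma}\label{lem:interval}
Consider a calm instance in which each $v\in A$ has more available colors than neighbors in $A$. In $O(\ell\log^2\ell)$ rounds, we can assign each $v\in A$ an available color so that, in $G[A]$,
\[
\sum_{v\in A}w(v)\operatorname{conf}(v)\le61\,w(A).
\]
Given a proper $O(\Delta^2)$-coloring, the same can be done in $O(\log^2\Delta)$ rounds, without partitions and without assuming calmness.
\end{lemma}
\begin{proof}
Let $d(v)$ be the degree of $v$ in $G[A]$. Node $v$ starts with a set $S_v$ of $2^{\lfloor\log(d(v)+1)\rfloor}>d(v)/2$ available colors. Let $I_v$ be the smallest interval of integers that contains $S_v$. For an ordered pair of adjacent nodes of $A$, define
\[
\phi(u,v)=\frac{|S_v\cap I_u|}{|S_u|\,|S_v|}\le\frac1{|S_u|}.
\]
Put $\phi(u)=\sum_{v}\phi(u,v)$ and $\Phi=\sum_uw(u)\phi(u)$. Initially $\Phi\le2w(A)$. When all sets are singletons, $\phi(u)=\operatorname{conf}(u)$.

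\paragraph{One level.} We go through the levels $j=\lfloor\log(\Delta+1)\rfloor,\dots,1$. At level $j$, all sets have size at most $2^j$, and the \emph{movers} are the nodes with $|S_v|=2^j$. A mover chooses a sign $\sigma_v\in\{\pm1\}$. It keeps the lower or the upper half of $S_v$ accordingly, and updates $I_v$.

The intervals spanned by the two halves of $S_u$ are disjoint subsets of $I_u$. Therefore the new value $\phi'(u,v)$, averaged over the signs, is at most $\phi(u,v)$. For example, if both nodes move, then
\[
\frac14\sum_{\sigma_u,\sigma_v}\frac{|S_v^{\sigma_v}\cap I_u^{\sigma_u}|}{|S_u|\,|S_v|/4}\le\frac{|S_v\cap I_u|}{|S_u|\,|S_v|}.
\]
The cases with one mover are the same calculation with one sum. Node $v$ can compute the at most four values of $\phi'(u,v)$ from the endpoints of the intervals of $u$ and from $|S_u|$. It sends them to $u$. This takes $O(1)$ rounds.

Expand $\phi'(u,v)$ as a multilinear polynomial in the signs, and let $m(u,v)$ be the coefficient of $\sigma_u\sigma_v$. It vanishes unless both nodes move. Since $\phi'(u,v)\ge0$, this coefficient is bounded in absolute value by the average. For two movers we thus have
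\begin{equation}\label{eq:m}
|m(u,v)|\le\phi(u,v)\le2^{-j}.
\end{equation}
The new potential satisfies
\begin{equation}\label{eq:expand}
\Phi'\le\Phi+\sum_ug_u\sigma_u+\sum_uw(u)\sigma_u\sum_vm(u,v)\sigma_v,
\end{equation}
where the sums range over movers and $u$ can compute $g_u$ in $O(1)$ rounds. All coefficients are multiples of $4^{-j}$, so they scale to $O(\log n)$-bit integers. Let $j_0=20s$.

\paragraph{Low levels, $j\le j_0$.} Here we proceed as in~\cite{GK21}. For an edge between movers, let $M_{uv}=w(u)m(u,v)+w(v)m(v,u)$. By~\eqref{eq:m}, $\sum|M_{uv}|\le\Phi$. Apply Lemma~\ref{lem:known}(c) with the weights $|M_{uv}|$, with $K=2j_0$, and with $\delta=1$. Go through the $K$ classes in order. A node $u$ chooses its sign so that
\[
\sigma_u\Big(g_u+\sum_{v\text{ in an earlier class}}M_{uv}\sigma_v\Big)\le0 .
\]
These expressions account for all sign-dependent terms of~\eqref{eq:expand} except those of monochromatic edges. Hence $\Phi'\le(1+1/j_0)\Phi$. The low levels together multiply $\Phi$ by at most $e$. They take $O(j_0(j_0+\log^*n))=O(\ell)$ rounds.

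\paragraph{High levels, $j>j_0$.} Take the largest scale $k$ with $20s_k\le j$. Then $\cP_k$ has radius $O(\ell/j)$, and $Q_k2^{-j}\le2^{-5s}\le\ell^{-2}$.

We use the small-bias family of~\cite{AGHP92}. Let identifiers have $b$ bits, and take a field $\mathbb F$ of characteristic $2$ with $b\ell^2\le|\mathbb F|<2b\ell^2$. A seed $(\alpha,\xi)\in\mathbb F^2$ defines the signs
\[
\sigma_v=(-1)^{\langle\xi,\,P_{\mathrm{id}(v)}(\alpha)\rangle},
\]
where $\langle\cdot,\cdot\rangle$ is the inner product of bit vectors. For a uniform seed and $v\ne v'$,
\[
\mathbb E[\sigma_v\sigma_{v'}]=\Pr[P_{\mathrm{id}(v)}(\alpha)=P_{\mathrm{id}(v')}(\alpha)]\in[0,\ell^{-2}].
\]
Each cluster $X$ of $\cP_k$ chooses its own seed for its own movers. For a mover $u$, let
\[
B(u,X)=\sum_{v\in X}m(u,v)\sigma_v,\qquad \phi_X(u)=\sum_{v\in X}\phi(u,v),
\]
with both sums over the movers adjacent to $u$. By~\eqref{eq:m},
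\[
\mathbb E\,|B(u,X)|\le\big(2^{-j}\phi_X(u)+\ell^{-2}\phi_X(u)^2\big)^{1/2}\le\sqrt{2^{-j}\phi_X(u)}+\phi_X(u)/\ell .
\]
Since $u$ is calm, fewer than $Q_k$ clusters contribute. The Cauchy--Schwarz inequality gives
\[
\sum_X\mathbb E\,|B(u,X)|\le\sqrt{Q_k2^{-j}\phi(u)}+\frac{\phi(u)}\ell\le\frac{\sqrt{\phi(u)}+\phi(u)}\ell\le\frac{2(1+\phi(u))}\ell .
\]
Node $u$ can evaluate $B(u,X)$ for every seed. By Lemma~\ref{lem:avg}, each cluster $X$ finds a seed for which $\sum_uw(u)|B(u,X)|$ is at most its expectation. This takes $O(\log\ell)$ aggregations.

The cluster then aggregates $\sum_{u\in X}g_u\sigma_u$ and flips all its signs if this sum is positive. Flipping changes no $|B(u,X)|$. The linear term in~\eqref{eq:expand} is now at most $0$, and the quadratic term is at most $\sum_{u,X}w(u)|B(u,X)|$. Therefore
\[
\Phi'+w(A)\le(1+2/\ell)\big(\Phi+w(A)\big).
\]
There are at most $\ell$ high levels. They take $\sum_{j\le\ell}O(\log\ell\cdot\ell/j)=O(\ell\log^2\ell)$ rounds.

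\paragraph{Conclusion.} At the end, $\Phi\le3e^3w(A)<61w(A)$. For the second claim, take $j_0=\lceil\log(\Delta+1)\rceil$, so that all levels are low. Using the given coloring in Lemma~\ref{lem:known}(c), each level takes $O(\log\Delta)$ rounds.
\end{proof}

\subsection{Rounding a Common Palette}

Now all nodes choose among the same $2^x$ colors, one bit at a time. A \emph{timetable} for $x$ levels gives each node integer times $\tau_v(1)<\dots<\tau_v(x)$. An edge $\{u,v\}$ has a \emph{tie} at level $j$ if $\tau_u(j)=\tau_v(j)$. Let $\ties(e)$ be the number of ties of the edge $e$. Each tie will cost a factor of two.

\begin{lemma}[Timetables]\label{lem:time}
Let $H$ be a properly $q$-colored graph with nonnegative edge weights $\omega$. Let $1\le x=O(\ell)$ and $g=\max\{1,\lceil\log x\rceil\}$. In $O(x(g+\log^*q))$ rounds, we can compute a timetable for $x$ levels with times in $[0,O(xg^2)]$ such that
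\[
\sum_e\omega(e)2^{\ties(e)}\le2\sum_e\omega(e).
\]
Each node also learns the times of its neighbors.
\end{lemma}
\begin{proof}
Let $K=32g$. Define
\[
a_0=\frac2K,\qquad a_i=\Big(1+\frac1g\Big)\,a_{i-1}\Big(1+\frac{a_{i-1}}2\Big).
\]
By induction, $a_i\le a_0e^{3i/(2g)}\le1/g$ for all $i\le g$.

For $i=0,\dots,g$, and for any spanning subgraph and any weights, we construct a timetable \emph{of order $i$}. It has $2^i$ levels and the following properties.
\begin{enumerate}
\item All times lie in $[0,P_i)$, where $P_i=K2^i(1+i/2)$.
\item The times for level $j$ lie in a window of $K2^i$ consecutive integers that depends only on $i$ and $j$.
\item $\sum_e\omega(e)2^{\ties(e)}\le(1+a_i)\sum_e\omega(e)$.
\end{enumerate}
For order $0$, apply Lemma~\ref{lem:known}(c) with $K$ classes and $\delta=1$. Use the class, in $\{0,\dots,K-1\}$, as the time.

For order $i\ge1$, apply Lemma~\ref{lem:known}(c) with two classes and $\delta=1/g$. Let $z_v\in\{0,1\}$ be the class of $v$, and let $H'$ be the spanning subgraph of monochromatic edges. Compute a timetable $\tau'$ of order $i-1$ for $H'$ with weights $\omega$. Then compute a second one, $\tau''$, for $H'$ with the weights $\omega(e)2^{\ties'(e)}$, where $\ties'$ counts the ties of $\tau'$. For $1\le j\le2^{i-1}$, set
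\[
\tau_v(j)=\tau'_v(j)+z_vK2^{i-1},\qquad
\tau_v(2^{i-1}+j)=P_{i-1}+\tau''_v(j)+z_vK2^{i-1}.
\]
The times of each node increase. Property 1 holds because $P_i=2P_{i-1}+K2^{i-1}$, and Property 2 is immediate.

By Property 2 for order $i-1$, edges outside $H'$ have no ties. The edges of $H'$ contribute at most $(1+a_{i-1})^2\omega(H')$, and $\omega(H')\le\frac12(1+1/g)\sum_e\omega(e)$. So the left side of Property 3 is at most
\[
\sum_e\omega(e)+(2a_{i-1}+a_{i-1}^2)\,\omega(H')\le(1+a_i)\sum_e\omega(e).
\]

We use the first $x$ levels of a timetable of order $g$. The recursion makes $O(x)$ calls to Lemma~\ref{lem:known}(c), each taking $O(g+\log^*q)$ rounds. Nodes announce their classes to all neighbors in $H$, who can then compute their times.
\end{proof}

\begin{lemma}\label{lem:uniform}
Let $H$ be a properly $q$-colored graph and $1\le x=O(\ell)$. Suppose each node has a positive integer weight $w(v)\le\poly(n)$ and a set $L_v\subseteq\{0,1\}^x$. In $O(x(\log^2x+\log^*q))$ rounds, we can choose strings $c_v\in\{0,1\}^x$ with
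\[
\sum_vw(v)\big(\mathbf 1[c_v\notin L_v]+\operatorname{conf}(v)\big)\le\sum_vw(v)\Big(1-\frac{|L_v|}{2^x}+\frac{2\deg_H(v)}{2^x}\Big).
\]
\end{lemma}
\begin{proof}
Apply Lemma~\ref{lem:time} with $\omega(\{u,v\})=w(u)+w(v)$. At time $\tau_v(j)$, node $v$ chooses its $j$-th bit and announces it. We use a potential with a term for each node and a term for each edge.

The term of $v$ is $w(v)$ times the fraction of the extensions of its current prefix that lie outside $L_v$. For an edge $e$, let $j_e$ be the number of bits that both endpoints have chosen, and let $t_e$ be the number of its ties at levels greater than $j_e$. The term of $e$ is $\omega(e)2^{j_e-x+t_e}$ if the endpoints agree on their first $j_e$ bits, and it is $0$ otherwise. By Lemma~\ref{lem:time}, the potential starts at most at the right side of the claim. It ends at the left side.

In one time step, $j_e$ grows by at most one, and the term of $e$ changes only when $j_e$ grows. If this happens at a tie, then $t_e$ drops by one, so the term cannot increase. Otherwise, one endpoint $v$ is choosing a bit that the other endpoint announced earlier. The new term then depends only on the choice of $v$, and its average over the two choices is the old term. We say that $v$ controls this term. The term of $v$ itself has the same averaging property.

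Node $v$ knows all these terms. It chooses the bit that minimizes the sum of its own term and the terms it controls. No term is controlled by two nodes, so the potential never increases.
\end{proof}

\section{Coloring Algorithms}\label{sec:alg}

\subsection{$(\mathit{Degree}+1)$-List Coloring}

\begin{proof}[Proof of Theorem~\ref{thm:list}]
Every uncolored node always has more available colors than uncolored neighbors. So we can apply Lemma~\ref{lem:interval} to any calm instance. Let $A'$ be the set of nodes with $\operatorname{conf}(v)\le121$. Then $w(A')\ge w(A)/2$. The monochromatic edges within $A'$ form a graph $H$ of maximum degree at most $121$.

We find a heavy independent set $I$ of $H$. Properly color $H$ with $O(1)$ colors by Lemma~\ref{lem:known}(a). Start with $I=\emptyset$ and go through the classes. A node $v$ joins $I$ if $w(v)\ge2w(N_H(v)\cap I)$, and its neighbors in $H$ then leave $I$. The set $I$ stays independent.

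Let $J$ be the set of nodes that ever join. Each class increases $w(I)$ by at least half the weight of its joining nodes, so finally $w(I)\ge w(J)/2$. Each node $v\in A'\setminus J$ has $w(v)<2w(N_H(v)\cap J)$, so $w(A')\le243\,w(J)$. Hence $w(I)\ge w(A)/972$. The nodes of $I$ keep their colors, and the partial coloring stays proper.

Lemma~\ref{lem:promote} now applies with $U=V$, $\rho=0.999$, and $T=O(\ell\log^2\ell)$. It gives $O(\ell^2\log^3\ell)$ rounds.

For the other bound, first compute a proper $O(\Delta^2)$-coloring by Lemma~\ref{lem:known}(a). Then repeat the above $O(\log n)$ times on all uncolored nodes with unit weights, using the second claim of Lemma~\ref{lem:interval}. Each repetition takes $O(\log^2\Delta)$ rounds.
\end{proof}

\subsection{$(1+\eps)\Delta$-Coloring}

In this subsection, constants may depend on $\eps$, and we assume $\Delta\ge1$. Embed the $\lceil(1+\eps)\Delta\rceil\le2\Delta$ colors in $\{0,1\}^m$, with $m$ minimal. Then $2^m<4\Delta$ and $m\le\ell+2$. Unused strings count as unavailable. Put
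\[
\beta=\eps/4,\qquad\gamma=\beta^2/500 .
\]
Every uncolored node always has at least $\eps\Delta\ge\beta2^m$ available colors. By Lemma~\ref{lem:known}(b), we split $V$ into $O(1)$ classes, each inducing maximum degree at most $\gamma2^m$. We color the classes one after another. Let $U$ be the current class.

A \emph{block} of size $2^x$ is the set of strings with a given prefix of length $m-x$. The following tool lets clusters assign nodes to blocks almost as well as independent random choices would.

\begin{lemma}[Tables]\label{lem:table}
Let $1\le y=O(\ell)$ be an integer. Consider the experiment that gives each possible identifier an independent uniform element of a finite set $\Omega$. Let $\mathcal E$ be a globally known family of at most $2^{2^y}$ events, each of probability at most $2^{-y-1}$.

Suppose each node $v$ of a weighted set $A$ names at most $z\le\poly(n)$ events of $\mathcal E$. Each named event depends only on the elements of the nodes in one cluster that meets $N[v]$. With $O(y)$ aggregations, we can fix the elements so that the nodes for which a named event occurs weigh at most $z2^{-y}w(A)$. Each node learns its own element and those of its neighbors.
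\end{lemma}
\begin{proof}
Draw $2^{3y+1}$ independent outcomes of the experiment, and call them rows. By Hoeffding's inequality, a fixed event occurs in more than a $2^{-y}$ fraction of the rows with probability at most $e^{-2^y}$. By a union bound, some table of rows avoids this for all events of $\mathcal E$. All nodes locally compute the first such table.

Each cluster chooses one row for its own nodes, using Lemma~\ref{lem:avg}. The cost of a row for $v$ is $w(v)$ times the number of its named events for that cluster that occur in the row. The total cost is at most $z2^{-y}w(A)$.
\end{proof}

\begin{lemma}[Assigning Blocks]\label{lem:block}
Consider a calm instance with $A\subseteq U$. In $O(\ell\log\ell)$ rounds, we can find a common $x\le40s$, a set $A'\subseteq A$ with $w(A\setminus A')\le2^{-s}w(A)$, and a block of size $2^x$ for each $v\in A'$, such that
\begin{enumerate}
\item the block of $v$ contains at least $\beta2^x/4$ colors available to $v$, and
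\item at most $\beta2^x/50$ neighbors of $v$ in $A'$ have the same block.
\end{enumerate}
\end{lemma}
\begin{proof}
If $m\le40s$, take $x=m$ and $A'=A$. Assume from now on that $m>40s$.

Each node holds $r=\ell^2$ \emph{candidates}. A candidate is a block, and it is initially the whole space. All nodes of $A$ start active. A node becomes inactive if an event that it names occurs, and it tells its neighbors. The \emph{load} of a candidate of $v$ is the number of candidates of active neighbors of $v$ that are the same block. Its \emph{density} is the fraction of its colors that are available to $v$. Initially, all loads are at most $\gamma r2^m$ and all densities are at least $\beta$.

\paragraph{Refining the candidates.} While the block size $2^x$ has $x>40s$, we pass to size $2^{x'}$ with $x'=\lceil x/2\rceil$. There are at most $\log\ell+1$ such steps. We maintain that the loads of active nodes are at most $2\gamma r2^x$.

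Take the largest scale $k$ with $20s_k\le x'$. Then $\cP_k$ has radius $O(\ell/x)$, and $Q_k\ell^3\le\gamma2^{x'}$. In the random experiment, each candidate is replaced by an independent uniform sub-block. An active node $v$ names the following events.
\begin{itemize}
\item For each candidate of $v$ and each cluster $X$ that meets $N[v]$, let $Y$ be the set of candidates of active neighbors in $X$ that are the same block. The event is that some sub-block receives more than $(1+1/\ell)|Y|2^{x'-x}+\ell^3$ members of $Y$. By~\eqref{eq:chernoff}, its probability is at most $2^xe^{-\ell^2/2}$.
\item The average density of the $r$ candidates of $v$ drops by more than $\ell^{-1/4}$. The new average has the old one as its expectation. By Hoeffding's inequality, the probability is at most $e^{-2\ell^{3/2}}$.
\end{itemize}
An event of the first kind is described by at most $2\gamma r2^x$ pairs of an identifier and a candidate index. An event of the second kind is described by an identifier and $r2^{x-x'}$ densities. So every event has a description of $2^x\poly(\ell)$ bits.

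Let $\mathcal E$ contain all events with such descriptions. Since $20s<x\le\ell+2$, Lemma~\ref{lem:table} applies with $y=3x$ and $z=rQ_k+1\le2^x$. It takes $O(x\cdot\ell/x)=O(\ell)$ rounds and deactivates weight at most $2^{-2x}w(A)$. Nodes compute their neighbors' candidates from the chosen rows, so the candidates need not be sent.

Suppose the loads were at most $\Lambda2^x$, with $\Lambda\ge\gamma r$. A node that stays active is calm, so its new loads are at most
\[
(1+1/\ell)\Lambda2^{x'}+Q_k\ell^3\le(1+2/\ell)\Lambda2^{x'}.
\]
Over all steps, $\Lambda$ grows from $\gamma r$ to at most $2\gamma r$, as claimed. The average density of an active node stays at least $\beta-(\log\ell+1)\ell^{-1/4}\ge\beta/2$.

\paragraph{Choosing one candidate.} Now $20s<x\le40s$. Call a candidate \emph{good} if its density is at least $\beta/4$. Each active node has at least $\beta r/4$ good candidates. It tells its neighbors which ones they are. This is $r$ bits and takes $O(\ell)$ rounds.

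In the random experiment, each active node chooses a uniform good candidate; we can take $\Omega=\{1,\dots,r!\}$. Fix a candidate of an active node $v$. The expected number of active neighbors of $v$ that choose the same block is at most
\[
2\gamma r2^x\cdot\frac4{\beta r}=\frac{8\gamma2^x}\beta .
\]
For each of its candidates and each cluster $X$ of $\cP_0$ that meets $N[v]$, node $v$ names one event. The event is that the number of these neighbors in $X$ exceeds $(1+1/\ell)$ times its expectation by more than $\ell^3$. By~\eqref{eq:chernoff}, its probability is at most $e^{-\ell^2/2}$. It is described by at most $2\gamma r2^x$ identifiers, each with two subsets of $\{1,\dots,r\}$.

So Lemma~\ref{lem:table} again applies with $y=3x$ and $z=2^x$, in $O(\ell)$ rounds. Let $A'$ be the set of nodes that remain active. Each of them has chosen a good candidate. The number of its neighbors in $A'$ with the same block is at most
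\[
\frac{9\gamma2^x}\beta+Q_0\ell^3\le\frac{10\gamma2^x}\beta=\frac{\beta2^x}{50}.
\]
The total deactivated weight is at most $(\log\ell+2)2^{-40s}w(A)\le2^{-s}w(A)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:slack}]
Given a calm instance with $A\subseteq U$, apply Lemma~\ref{lem:block}. We color nodes of $A'$ only from their own blocks, so nodes with different blocks cannot conflict. Throughout, each uncolored node of $A'$ has at least $(\beta/4-\beta/50)2^x\ge\beta2^x/5$ available colors in its block.

Let $H$ be the graph on the uncolored nodes of $A'$ that joins neighbors with the same block. Identify each block with $\{0,1\}^x$, and apply Lemma~\ref{lem:uniform} with the available colors as the sets $L_v$. Its right side is at most a fraction
\[
1-\frac\beta5+\frac{2\beta}{50}\le1-\frac\beta{10}
\]
of the weight of $H$. Every node with an unavailable color or a conflict contributes at least its weight to the left side. The other nodes keep their colors, and they carry at least a $\beta/10$ fraction of the weight of $H$.

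We repeat this trial $\lceil10s/\beta\rceil$ times. That takes $O(s\cdot s\log^2\ell)=O(\ell\log^2\ell)$ rounds and leaves weight at most $2^{-s}w(A')$ of $A'$ uncolored. So Lemma~\ref{lem:promote} applies with $\rho=2^{1-s}$ and $T=O(\ell\log^2\ell)$. It colors $U$ in
\[
O(\ell\log^3\ell\cdot\ell/s)=O(\ell^{3/2}\log^3\ell)
\]
rounds. There are $O(1)$ classes $U$.

For the other bound, first compute a proper $O(\Delta^2)$-coloring. In each class $U$, use the whole space as the single block and use unit weights. The two conditions of Lemma~\ref{lem:block} then hold with $x=m$. Run the trial $O(\log n)$ times. Each run takes $O(\log\Delta\cdot\log^2\log\Delta)$ rounds.
\end{proof}

\section{The Algorithm for Cluster Sampling}\label{sec:sample}

It remains to prove Lemma~\ref{lem:sample}. We first sample at a constant rate and then amplify.

\subsection{Sampling at a Constant Rate}

Let $p=2^{14}$. A \emph{group} held by a node $v$ is a set of $p$ clusters that meet $N[v]$. A set of clusters \emph{hits} a group if it contains one of its members.

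\begin{lemma}\label{lem:weak}
Suppose the clusters have positive costs $\kappa(X)$ with sum at most $K$. Suppose the nodes hold groups with weights of sum at most $W$. Assume that $K$ and $W$ are known, and that the weights are $O(\log n)$-bit integer multiples of a known unit. With $O(\log^2\ell)$ aggregations, we can pick clusters of total cost at most $K/64$ such that the groups they do not hit weigh at most $W/128$.
\end{lemma}
\begin{proof}
We first color the clusters so that few pairs inside groups are monochromatic. We use the polynomial color reduction of~\cite{Lin92,Kuh09}, starting from the identifiers of the centers.

Suppose the current colors have $b$ bits, and write $P_X$ for the polynomial of the color of $X$. Take a field $\mathbb F$ of characteristic $2$ with $2p^2b\le|\mathbb F|<4p^2b$. For a cluster $X$ and $\alpha\in\mathbb F$, consider each group that contains $X$, and count its members $X'$ that have a different color and satisfy $P_{X'}(\alpha)=P_X(\alpha)$. The cost of $\alpha$ for $X$ is the sum of these counts, weighted by the group weights. The holders of the groups can evaluate their shares of it.

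The average cost is at most $1/(2p)$ times the weight of the groups that contain $X$. By Lemma~\ref{lem:avg}, $X$ finds an $\alpha$ whose cost is at most the average. It takes the new color $(\alpha,P_X(\alpha))$. A pair that becomes monochromatic is counted in these costs, and the costs sum to at most $W/2$.

Do this twice. It takes $O(\log\ell)$ aggregations and leaves $O(\log^2\ell)$ colors. If the group $\Gamma$ has weight $w_\Gamma$ and contains $\mu_\Gamma$ monochromatic pairs, then $\sum_\Gamma w_\Gamma\mu_\Gamma\le W$.

Now go through the colors in order, with one aggregation for each. The \emph{gain} of a cluster $X$ of the current color is the weight of the groups that contain $X$ and have not been hit so far. We pick $X$ if its gain is at least $\lambda\kappa(X)$, where $\lambda=128W/K$.

A group contributes to the gains of picked clusters only in the first color that hits it. It has at most $1+\mu_\Gamma$ members of that color. So the gains of the picked clusters sum to at most $2W$, and their cost is at most $2W/\lambda=K/64$.

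A group that is never hit contributes to the gains of all its $p$ members, none of which is picked. So these groups weigh at most $\lambda K/p=W/128$.
\end{proof}

\subsection{Amplifying the Sampling Rate}

\begin{proof}[Proof of Lemma~\ref{lem:sample}]
Each $v\in U$ starts with a set $Y_v$ of exactly $2^{15t}$ clusters that meet $N[v]$. We perform $t$ steps. We maintain that, after $i$ steps, the current costs sum to at most $2^iK$ and the current weights sum to at most $2^iW$.

In step $i+1$, node $v$ splits $Y_v$ into groups of size $p$ and divides its current weight equally among them. The group weights are multiples of $2^{-15t}$. We apply Lemma~\ref{lem:weak} with the bounds $2^iK$ and $2^iW$. Then we update as follows.
\begin{itemize}
\item The cost of each picked cluster is multiplied by $64$.
\item If at least half of the groups of $v$ are hit, then $v$ \emph{succeeds}. It replaces $Y_v$ by one picked cluster from each of exactly half of its groups. This divides $|Y_v|$ by $2p=2^{15}$.
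\item Otherwise $v$ \emph{fails}. It keeps $Y_v$, and its weight is multiplied by $64$.
\end{itemize}
Before each step, $|Y_v|$ is a positive power of $2^{15}$, so these operations are well defined. The picked clusters cost at most $2^iK/64$. The failing nodes weigh at most twice as much as the groups that are not hit, so they weigh at most $2^iW/64$. Both bounds therefore at most double. All numbers have $O(\log n)$ bits, because $t\le\ell$.

At the end, select the clusters that were picked in at least $t/2$ steps. Their costs were multiplied by at least $64^{t/2}=8^t$. So their original costs sum to at most $2^tK/8^t=4^{-t}K$. In the same way, the nodes that failed at least $t/2$ times have original weight at most $4^{-t}W$.

Any other node $v\in U$ succeeded more than $t/2$ times. Its final set $Y_v$ is nonempty, and each member was picked in every step in which $v$ succeeded. So $N[v]$ meets a selected cluster. We used $O(t\log^2\ell)$ aggregations.
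\end{proof}

\end{document}
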